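\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Io}{I^{\circ}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[K\"ahler groups acting on the interval]{Actions of K\"ahler groups on the compact interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the actions of K\"ahler groups on $[0,1]$ by orientation preserving diffeomorphisms of class $C^{2}$. If $X$ is a compact K\"ahler manifold, such an action of $\pi_{1}(X)$ without interior fixed point is either abelian or factors through a holomorphic map of $X$ onto a curve of genus at least $2$. This is false in class $C^{1+\varepsilon}$ for every $\varepsilon<1$. It follows that a K\"ahler group embeds in $\Diff^{2}_{+}([0,1])$ if and only if it is residually free. In particular no lattice of $PU(n,1)$, $n\geqslant 2$, has a faithful $C^{2}$ action on $[0,1]$, although some cocompact ones act faithfully by homeomorphisms.
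\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold with universal covering $\Xt$, let $\Gamma=\pi_{1}(X)$, and let $I=[0,1]$. A homomorphism $\rho:\Gamma\rightarrow\Diff^{r}_{+}(I)$ defines a compact Levi flat manifold
\begin{equation*}
L_{\rho}=(\Xt\times I)/\Gamma .
\end{equation*}
Its leaves are coverings of $X$ and its boundary consists of two leaves isomorphic to $X$. There are two evident families of examples: those with abelian holonomy, and those which are pulled back by a holomorphic map from $X$ to a curve. We are concerned with the question whether there are others, and with the related question of which K\"ahler groups $\Gamma$ embed in $\Diff^{r}_{+}(I)$.

For isometric actions, results of this kind go back to Carlson and Toledo \cite{CT} for real hyperbolic spaces and to Gromov and Schoen \cite{GS} for trees. Py \cite{Py} showed that K\"ahler subgroups of right-angled Artin groups are virtually subgroups of products of surface groups and abelian groups, and Delzant and Py \cite{DP} treated cubulable K\"ahler groups. The closest earlier result for diffeomorphisms is due to Claudon, Loray, Pereira and Touzet \cite{CLPT}: a representation of $\Gamma$ in the group of formal diffeomorphisms of one variable is virtually abelian or, modulo a finite center, factors through an orbifold curve. This applies to real analytic actions on $I$. It gives no information about diffeomorphisms which are infinitely tangent to the identity at the endpoints.

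A case of particular interest is that of lattices in simple Lie groups with trivial center. In higher rank, Deroin and Hurtado \cite{DH} proved that lattices do not act faithfully on $I$, even by homeomorphisms. By Thurston's stability theorem \cite{Th}, subgroups of $\Diff^{1}_{+}(I)$ are locally indicable, which excludes lattices with property (T). By Plante and Thurston \cite{PT}, nilpotent subgroups of $\Diff^{2}_{+}(I)$ are abelian, which excludes the noncocompact lattices of $PU(n,1)$, $n\geqslant2$. On the other hand surface groups embed in $\Diff^{\infty}_{+}(I)$ (see \cite{MS}).

The cocompact lattices of $PU(n,1)$, $n\geqslant 2$, are not covered by these results. Agol and Stover \cite{AS} found one in $PU(2,1)$ which is RFRS, hence locally indicable and left orderable (see \cite{DH}), so it acts faithfully on $I$ by homeomorphisms. The obstructions to $C^{2}$ actions which were developed for mapping class groups and right-angled Artin groups (\cite{BKK}, \cite{KK}) rely on commuting elements, and these lattices contain no copy of $\Z^{2}$. Hyperbolic groups of piecewise linear homeomorphisms of the circle have recently been classified \cite{DEKK}, but to our knowledge it was not known whether a cocompact complex hyperbolic lattice can embed in $\Diff^{2}_{+}(I)$, or even in $\Diff^{\infty}_{+}(I)$.

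We answer these questions for all K\"ahler groups and all $r\geqslant2$. We prove that if $L_{\rho}$ has no compact leaf in its interior, then it belongs to one of the two families above (Theorem \ref{main}). The factorization holds for $\rho$ itself and not only up to semiconjugacy, so it determines the kernel of the action. We deduce that a K\"ahler group embeds in $\Diff^{2}_{+}(I)$ exactly when it is residually free (Theorem \ref{kernel}), and that the only nontrivial hyperbolic K\"ahler groups which do so are the surface groups. The regularity in Theorem \ref{main} is optimal in the H\"older scale (Example \ref{sharp}).

Section \ref{pencils} collects known facts on pencils. In Section \ref{affine} we study the actions which are semiconjugate to affine ones. In Section \ref{cocycles} we associate to a $C^{2}$ action a family of cocycles with values in $L^{2}$ spaces, which measure the failure of the action to preserve the affine structure of $I$. They are modelled on the Liouville cocycle used by Navas \cite{N02}. The main point is that they do not all vanish in \emph{reduced} cohomology, unless the action is semiconjugate to an affine one.

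In Section \ref{harmonic} we represent these cocycles by bounded pluriharmonic functions and obtain a holomorphic $1$-form of rank one. In Section \ref{rankone} we show that such a form yields a pencil whose fibre group has an interior fixed point. In Section \ref{fibre} the same cocycles, restricted to wandering intervals, show that the fibre group acts trivially. The main results are proved in the last section.

\section{Pencils on compact K\"ahler manifolds}\label{pencils}

\begin{notation}
We fix the following data:

- $(X,\omega)$ a compact connected K\"ahler manifold of dimension $n$, with $n\geqslant2$ until Section \ref{final};

- $\Xt$ its universal covering and $\Gamma$ the group of deck transformations;

- $I=[0,1]$, $\Io=\,]0,1[$, and $|B|$ the length of an interval $B$;

- $d^{c}=i(\overline{\partial}-\partial)$.

Unless otherwise stated, actions on intervals preserve the orientation. A fixed point of a group is a point fixed by all its elements.
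\end{notation}

\subsection{The fibre group of a pencil}

\begin{definition}
A \emph{pencil} is a surjective holomorphic map $p:X\rightarrow C$ with connected fibres onto a compact Riemann surface. Its \emph{fibre group} $R_{p}$ is the image in $\Gamma$ of the fundamental group of a regular fibre.
\end{definition}

\begin{remark}\label{rem pencil}
i) The group $R_{p}$ is finitely generated and normal, and $\Gamma/R_{p}$ is the orbifold fundamental group of $C$ (see for instance \cite[Section 4.1]{D08}). The kernel of $\Gamma/R_{p}\rightarrow\pi_{1}(C)$ is generated by elements of finite order. So a homomorphism from $\Gamma$ to a torsion free group which kills $R_{p}$ factors through the surjection $p_{\ast}:\Gamma\rightarrow\pi_{1}(C)$.

ii) Let $\widetilde{Y}\subset\Xt$ be a component of the preimage of a regular fibre $Y$. Its stabilizer is $R_{p}$, and $\widehat{Y}=\widetilde{Y}/R_{p}$ is a copy of $Y$ in $\Xt/R_{p}$. The manifolds $\widehat{Y}$ are the fibres of a smooth fibration of the complement of a proper analytic subset of $\Xt/R_{p}$. This complement is connected, so the $\widehat{Y}$ are all homologous.

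iii) Up to isomorphism of the base, $X$ has only finitely many pencils with base of genus at least $2$ (see \cite[Section 4.1]{D08}).
\end{remark}

\subsection{Characters and affine representations}

We use two known criteria for the existence of a pencil.

\begin{theorem}[Napier and Ramachandran \cite{NR}; see also \cite{D10}]\label{NR}
If the kernel of a surjective homomorphism $\tau:\Gamma\rightarrow\Z$ is not finitely generated, there is a pencil $p$ such that $R_{p}\subset\ker\tau$.
\end{theorem}

\begin{theorem}[Beauville, Simpson, Campana; see \cite{Be} and the main theorem of \cite{D08}]\label{GL}
If $a:\Gamma\rightarrow\C^{\ast}$ is a character of infinite order and $H^{1}(\Gamma,\C_{a})\neq0$, there is a pencil $p$ such that $R_{p}\subset\ker a$.
\end{theorem}

By Hodge theory, for every homomorphism $\tau:\Gamma\rightarrow\R$ there is a pluriharmonic function $u$ on $\Xt$ such that
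\begin{equation}
u(\gamma x)=u(x)+\tau(\gamma),\qquad\gamma\in\Gamma. \label{u}
\end{equation}
The following complement to Theorem \ref{GL} is also known, and its proof is essentially that of \cite{Be}.

\begin{lemma}\label{affine rep}
A homomorphism $\gamma\mapsto(t\mapsto a(\gamma)t+b(\gamma))$ from $\Gamma$ to the group of increasing affine maps of $\R$ whose image is not abelian is trivial on the fibre group of some pencil.
\end{lemma}

\begin{proof}
The character $a$ is nontrivial and positive, and $b$ is not a coboundary. Let $p$ be given by Theorem \ref{GL} and let $u$ satisfy (\ref{u}) with $\tau=\log a$. Among the functions $h:\Xt\rightarrow\R$ such that $h\circ\gamma=a(\gamma)h+b(\gamma)$, the Hodge theorem gives a smooth one which minimizes $\int_{X}e^{-2u}|dh|^{2}\omega^{n}$. It satisfies $d(e^{-2u}d^{c}h)\wedge\omega^{n-1}=0$.

Set $A=\partial u\wedge\partial h$, $Q=2i(A-\overline{A})$ and $P=2i(\partial\overline{\partial}h-\partial u\wedge\overline{\partial}h+\overline{\partial}u\wedge\partial h)$. Then
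\begin{equation*}
d(e^{-2u}d^{c}h)=e^{-2u}(P+Q),\qquad dd^{c}h+2d^{c}u\wedge dh=P-Q.
\end{equation*}
So the real $(1,1)$-form $P$ is primitive and $P-Q$ is closed. The form $(P-Q)\wedge e^{-2u}d^{c}h$ is $\Gamma$-invariant, and Stokes' formula gives
\begin{equation*}
0=\int_{X}e^{-2u}(P^{2}-8A\wedge\overline{A})\wedge\omega^{n-2}.
\end{equation*}
Since $P^{2}\wedge\omega^{n-2}\leqslant0$, we get $A=0$.

The function $u$ is $R_{p}$-invariant, so by the maximum principle it is constant on each $\widetilde{Y}$. Since $\partial u\not\equiv0$ and $\partial u\wedge\partial h=0$, the real function $h$ is also constant on each $\widetilde{Y}$. Hence $b=0$ on $R_{p}$.
\end{proof}

\section{Actions of affine type}\label{affine}

\begin{definition}
An action of a group $G$ on an open interval $J$ is \emph{of affine type} if there are a nonconstant nondecreasing function $\theta:J\rightarrow\R$ and numbers $a(\gamma)>0$, $b(\gamma)$ such that
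\begin{equation}
\theta\circ\gamma=a(\gamma)\theta+b(\gamma),\qquad\gamma\in G. \label{theta}
\end{equation}
\end{definition}

\begin{remark}\label{rem affine}
The function $\theta$ need not be continuous. The couple $(a,b)$ is a homomorphism to the affine group. Its kernel preserves the intervals $\{\theta>c\}$, so it has a fixed point in $J$. An action with a fixed point in $J$ is of affine type, with $\theta$ a step function.
\end{remark}

We will often use the following estimate. Let $h_{0}=id$ and $h_{j}=g_{j}h_{j-1}$, where the functions $\log g_{j}'$ are $L$-Lipschitz. Then, for $t,t'$ in an interval $B$,
\begin{equation}
|\log h_{l}'(t)-\log h_{l}'(t')|\leqslant L\sum_{j<l}|h_{j}B|. \label{dist}
\end{equation}

The next statement is a variant of Kopell's lemma \cite{Ko}. For related arguments with a linear action on $\operatorname{Hom}(R,\R)$, see \cite{BMNR}.

\begin{proposition}\label{normal}
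Let $G$ act on $I$ by $C^{2}$ diffeomorphisms without fixed point in $\Io$. Let $R$ be a finitely generated normal subgroup which has a fixed point in $\Io$, and let $J$ be a component of $I\setminus\Fix(R)$. Then the $G$-orbit of $J$ is infinite and the action of $R$ on $J$ is not of affine type.
\end{proposition}

\begin{proof}
The group $G$ permutes the components of $I\setminus\Fix(R)$. One endpoint of $J$ is in $\Io$, so some $g\in G$ moves $J$, and the components $J_{l}=g^{l}J$, $l\in\Z$, are pairwise disjoint. By (\ref{dist}) there is $c>0$ such that $(g^{l})'\geqslant c|J_{l}|$ on $J$ for all $l$.

Let $r\in R$. Since $rJ_{l}=J_{l}$, the derivative $r'$ takes the value $1$ on $J_{l}$, so $|r(t)-t|\leqslant C_{r}|J_{l}|^{2}$ on $J_{l}$. Therefore $r_{l}=g^{-l}rg^{l}$ satisfies $|r_{l}(t)-t|\leqslant C_{r}|J_{l}|/c$ on $J$, and $r_{l}\rightarrow id$ uniformly on $J$ as $l\rightarrow\pm\infty$.

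Suppose that (\ref{theta}) holds for $R$ on $J$. Evaluating at two continuity points of $\theta$ where it takes different values, we find $a(r_{l})\rightarrow1$ and $b(r_{l})\rightarrow0$. Set $\lambda=\log a$ if $a\not\equiv1$, and $\lambda=b$ otherwise. Then $\lambda\in\operatorname{Hom}(R,\R)$, and $\lambda\neq0$ because $R$ has no fixed point in $J$. Conjugation by $g$ induces an automorphism $T$ of this finite dimensional space, and $T^{l}\lambda\rightarrow0$ both as $l\rightarrow+\infty$ and as $l\rightarrow-\infty$. The Jordan decomposition of $T$ gives $\lambda=0$, a contradiction.
\end{proof}

The next lemma is of Denjoy type, and we prove it by the argument of Schwartz \cite{Sc}.

\begin{lemma}\label{dense}
Let a finitely generated group $G$ act on $I$ by $C^{2}$ diffeomorphisms. Let $\theta:\Io\rightarrow\R$ be nondecreasing with $\theta\circ\gamma=\theta+\tau(\gamma)$ for $\gamma\in G$. If $\tau(G)$ is dense in $\R$, then $\theta$ is injective.
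\end{lemma}

\begin{proof}
The image of $\theta$ is dense, so $\theta$ is continuous and proper. Choose $f,g\in G$ such that $\tau(f)>0>\tau(g)$ and $\tau(f)/\tau(g)$ is irrational. Set $h_{0}=id$, $h_{j+1}=fh_{j}$ if $\tau(h_{j})\leqslant0$, and $h_{j+1}=gh_{j}$ otherwise. The numbers $\tau(h_{j})$ are bounded and pairwise distinct.

Suppose that $B=\theta^{-1}(c)$ is not a point. The intervals $h_{j}B$ are disjoint, so $\sum|h_{j}B|\leqslant1$. Let $L$ be a Lipschitz constant for $\log f'$ and $\log g'$, and let $B'\subset\Io$ be a compact interval adjacent to $B$ with $0<|B'|\leqslant e^{-2L}|B|$. By induction, applying (\ref{dist}) to $B\cup B'$, we have $|h_{j}B'|\leqslant|h_{j}B|$ for all $j$. So $|h_{j}B'|\rightarrow0$. But the intervals $h_{j}B'$ stay in a compact subset of $\Io$, and $|\theta(h_{j}B')|=|\theta(B')|>0$. This contradicts the uniform continuity of $\theta$ on compact sets.
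\end{proof}

The last lemma of this section combines the classical trichotomy for actions on the line (see \cite[Section 1]{N18}) with an observation of Bonatti, Crovisier and Wilkinson (see \cite[Proposition 4.2.25]{N11}).

\begin{lemma}\label{compress}
Let $J$ be a bounded open interval and let a finitely generated group $G$ act on $\overline{J}$ by $C^{2}$ diffeomorphisms. Suppose that the action on $J$ is not of affine type. Then there are a compact interval $A\subset J$ and $g_{0},g_{1}\in G$ such that:

i) every compact interval of $J$ is mapped into $A$ by some element of $G$;

ii) $g_{0}A$ and $g_{1}A$ are disjoint and contained in $A$;

iii) $\sup_{A}g_{0}'<1$.
\end{lemma}

\begin{proof}
Since $G$ is finitely generated and has no fixed point in $J$, it has a nonempty minimal closed invariant set in $J$, which accumulates at both ends of $J$ (see \cite[Section 2.1]{N11}). This set is not discrete, for otherwise its counting function would satisfy (\ref{theta}). Collapsing its gaps, we obtain a continuous proper nondecreasing map $\mu:J\rightarrow\R$ which semiconjugates the action to a minimal action on $\R$.

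Call a compact interval of $\R$ \emph{compressible} if $G$ can map it into every nonempty open set. By H\"older's theorem a free action on $\R$ is of affine type. So some element acts nontrivially on $\R$ with a fixed point. Its powers make some nondegenerate interval converge to a point. By minimality this interval is compressible, and every point has a compressible neighborhood. Fix a compressible interval $[c,d]$, $c<d$, and $f,g\in G$ which map it to disjoint subintervals of $]c,d[$. Set $A=\mu^{-1}([c,d])$.

Let $T(x)=\sup\{y:[x,y]\text{ is compressible}\}$. Then $T(x)>x$, and $T$ is nondecreasing and commutes with $G$. If $T$ is infinite at some point, it is infinite everywhere, and i) holds. Suppose that $T$ is finite. The set where $T$ is locally constant is open and invariant, and it is not $\R$, so it is empty. Thus $T$ is strictly increasing. Also $T^{l}(c)\rightarrow+\infty$, because a finite limit would have no compressible neighborhood. Hence the intervals $A_{l}=\mu^{-1}([T^{l}c,T^{l}d])$ converge to the right endpoint $e$ of $J$, and $fA_{l}$, $gA_{l}$ are disjoint subintervals of $A_{l}$. In particular $f$ and $g$ have fixed points accumulating at $e$, so $f'(e)=g'(e)=1$. Then $|fA_{l}|+|gA_{l}|>|A_{l}|$ for large $l$, which is absurd. This proves i).

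The intervals $f^{j}gA$, $j\geqslant0$, are pairwise disjoint. By (\ref{dist}), $\sup_{A}(f^{j}g)'\rightarrow0$. We take $g_{1}=g$ and $g_{0}=f^{j}g$ with $j$ large.
\end{proof}

\section{The cocycles associated to an action}\label{cocycles}

\begin{notation}
For an interval $B$ set $Z(B)=B\times\,]0,+\infty[$, and set $Z=Z(\Io)$. An increasing $C^{1}$ diffeomorphism $\gamma$ between intervals acts on these spaces by
\begin{equation*}
\gamma(t,s)=(\gamma(t),s/\gamma'(t))
\end{equation*}
and preserves the measure $dt\,ds$. It acts diagonally on $Z(B)^{k}$ and preserves the product measure, which we denote by $m$.
\end{notation}

\begin{definition}
Let $k\geqslant2$. The \emph{shape} of $z=((t_{1},s_{1}),\dots,(t_{k},s_{k}))\in Z(\R)^{k}$ is
\begin{equation*}
\kappa(z)=(x_{i},y_{i})_{2\leqslant i\leqslant k}\in\R^{2k-2},\qquad x_{i}=s_{1}(t_{i}-t_{1}),\quad y_{i}=\log(s_{i}/s_{1}).
\end{equation*}
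It is invariant under increasing affine maps of $\R$. We fix a countable family of smooth compactly supported functions $\varphi:\R^{2k-2}\rightarrow[0,1]$ which separates points, and we denote by $\mathcal{S}_{k}$ the set of the functions $\sigma=\varphi\circ\kappa$.
\end{definition}

\begin{lemma}\label{L2}
If $\sigma\in\mathcal{S}_{k}$ and $\gamma\in\Diff^{2}_{+}(I)$, then $\sigma\circ\gamma-\sigma\in L^{2}(Z^{k})$.
\end{lemma}

\begin{proof}
For some $\xi_{i}$ between $t_{1}$ and $t_{i}$ we have
\begin{equation*}
x_{i}(\gamma z)=x_{i}(z)\frac{\gamma'(\xi_{i})}{\gamma'(t_{1})},\qquad y_{i}(\gamma z)=y_{i}(z)-\log\frac{\gamma'(t_{i})}{\gamma'(t_{1})}.
\end{equation*}
So if $\sigma(\gamma z)\neq\sigma(z)$, then $\kappa(z)$ lies in a compact set which depends only on $\gamma$ and $\varphi$. For such $z$ we have $|t_{i}-t_{1}|=O(1/s_{1})$, and therefore $|\sigma(\gamma z)-\sigma(z)|\leqslant C\min(1,1/s_{1})$. Since $dm=dt_{1}\,ds_{1}\prod_{i\geqslant2}e^{y_{i}}dx_{i}\,dy_{i}$, this function is square integrable.
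\end{proof}

\begin{definition}
Let $J\subset\Io$ be an open interval, let $G$ act on $\overline{J}$ by $C^{2}$ diffeomorphisms, and let $W\subset Z(J)^{k}$ be a $G$-invariant Borel set. We say that $\sigma\in\mathcal{S}_{k}$ is \emph{$G$-trivial on $W$} if there are $v_{j}\in L^{2}(W)$ such that
\begin{equation*}
\Vert(\sigma-v_{j})\circ\gamma-(\sigma-v_{j})\Vert_{L^{2}(W)}\rightarrow0\qquad\text{for every }\gamma\in G.
\end{equation*}
\end{definition}

In other words, the cocycle given by Lemma \ref{L2} vanishes in the reduced cohomology of $G$ with coefficients in $L^{2}(W)$.

\begin{proposition}\label{nonvanishing}
Let $J\subset\Io$ be an open interval and let a finitely generated group $G$ act on $\overline{J}$ by $C^{2}$ diffeomorphisms. Suppose that the action on $J$ is not of affine type. Then there is a $G$-invariant Borel set $W\subset Z(J)^{2}$ of positive measure with the following property. For every $k\geqslant2$ and every $G$-invariant Borel set $W'\subset W\times Z(J)^{k-2}$ of positive measure, some $\sigma\in\mathcal{S}_{k}$ is not $G$-trivial on $W'$.
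\end{proposition}

\begin{proof}
Let $A,g_{0},g_{1}$ be given by Lemma \ref{compress} and fix $t_{0}\in A$. Since $|g_{0}^{l}A|$ decreases exponentially, the maps $(g_{0}^{l}-g_{0}^{l}(t_{0}))/(g_{0}^{l})'(t_{0})$ converge in $C^{1}(A)$ to a map $\psi$ with $\psi'>0$. By the affine invariance of $\kappa$,
\begin{equation}
\kappa(g_{0}^{l}z)\rightarrow\kappa(\psi z),\qquad z\in Z(A)^{k}. \label{lin}
\end{equation}

For a compact interval $B\subset J$, the set $G_{B}=\{\gamma\in G:\gamma B\subset A\}$ is not empty. We say that $z\in Z(B)^{2}$ is \emph{determined on $B$} if $\kappa(\psi\gamma z)$ does not depend on $\gamma\in G_{B}$. Then $z$ is determined on every larger interval. Let $W$ be the set of the $z\in Z(J)^{2}$ which are determined on no compact interval of $J$. It is a Borel set, and it is invariant because $G_{\gamma B}=G_{B}\gamma^{-1}$.

\emph{Step 1: $m(W)>0$.} Suppose that $m(W)=0$. By Fubini's theorem there are $z_{1}=(t_{1},s_{1})$ and a set $E\subset J$ of full measure such that, for each $t\in E$, we have $(z_{1},(t,s))\notin W$ for some $s$. Choose an increasing exhaustion of $J$ by compact intervals $B_{l}$, and elements $\gamma_{l}\in G_{B_{l}}$. For $g\in G$, $t\in J$ and $l$ large, set
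\begin{equation*}
\theta_{l}^{g}(t)=s_{1}\,\frac{\psi\gamma_{l}g(t)-\psi\gamma_{l}g(t_{1})}{(\psi\gamma_{l}g)'(t_{1})}.
\end{equation*}
This is the first coordinate of $\kappa(\psi\gamma_{l}g(z_{1},(t,s)))$. For every compact interval $B$ we have $\gamma_{l}g\in G_{B}$ when $l$ is large. Hence, for $t\in E$, the sequence $\theta_{l}^{g}(t)$ is eventually equal to a number $\theta(t)$ which does not depend on $g$. The function $\theta$ is strictly increasing on $E$.

By definition $\theta_{l}^{id}\circ g=a_{l}\theta_{l}^{g}+b_{l}$, with constants $a_{l}>0$ and $b_{l}$. Evaluating at two points of $E\cap g^{-1}E$, we see that $a_{l}$ and $b_{l}$ are eventually constant. So (\ref{theta}) holds for $g$ on the dense set $E\cap g^{-1}E$. The function $t\mapsto\inf\{\theta(t'):t'\in E,\ t'>t\}$ then satisfies (\ref{theta}) on all of $J$, contrary to the hypothesis.

\emph{Step 2.} Let $W'$ be as in the statement and let $\sigma=\varphi\circ\kappa$ be $G$-trivial on $W'$, with associated sequence $v_{j}$. Set $W_{A}=W'\cap Z(A)^{k}$ and
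\begin{equation*}
Pv=\tfrac{1}{2}(v\circ g_{0}+v\circ g_{1})
\end{equation*}
for functions $v$ on $W_{A}$. The sets $g_{0}W_{A}$ and $g_{1}W_{A}$ are disjoint subsets of $W_{A}$ and $m$ is invariant, so $\Vert Pv\Vert^{2}\leqslant\frac{1}{2}\Vert v\Vert^{2}$ in $L^{2}(W_{A})$. Thus $1-P$ is invertible on this space. By hypothesis $(1-P)v_{j}\rightarrow\sigma-P\sigma$ in $L^{2}(W_{A})$. So $v_{j}$ converges in $L^{2}(W_{A})$ to a function $v$, and for every $\gamma\in G$
\begin{equation}
(\sigma-v)\circ\gamma=\sigma-v\qquad\text{a.e. on }W_{A}\cap\gamma^{-1}W_{A}. \label{inv}
\end{equation}
In particular
\begin{equation*}
\int_{W_{A}}|\sigma\circ g_{0}^{l}-(\sigma-v)|^{2}dm=\int_{g_{0}^{l}W_{A}}|v|^{2}dm\rightarrow0,
\end{equation*}
because the sets $g_{0}^{l}W_{A}$ decrease to a null set. By (\ref{lin}), $(\sigma-v)(z)=\sigma(\psi z)$ for almost every $z\in W_{A}$. Now (\ref{inv}) shows that, for almost every $z\in W'$, the number $\sigma(\psi\gamma z)$ is the same for all $\gamma\in G$ such that $\gamma z\in Z(A)^{k}$.

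If every $\sigma\in\mathcal{S}_{k}$ were $G$-trivial on $W'$, the same would be true of $\kappa(\psi\gamma z)$, for almost every $z=(z_{1},\dots,z_{k})\in W'$. Then $(z_{1},z_{2})$ would be determined on any compact interval containing $t_{1},\dots,t_{k}$. This is impossible since $(z_{1},z_{2})\in W$.
\end{proof}

\section{Pluriharmonic representatives}\label{harmonic}

In Sections \ref{harmonic}, \ref{rankone} and \ref{fibre} we fix an action of $\Gamma$ on $I$ by $C^{2}$ diffeomorphisms without fixed point in $\Io$.

\begin{notation}
We denote by $\mathcal{H}_{k}$ the complex Hilbert space $L^{2}(Z^{k})$ with the unitary representation $\pi(\gamma)v=v\circ\gamma^{-1}$. An \emph{$\mathcal{H}_{k}$-valued form on $X$} is a form $\alpha$ on $\Xt$ with values in $\mathcal{H}_{k}$ such that $\gamma^{\ast}\alpha=\pi(\gamma)\alpha$. A function $\Phi$ on $\Xt\times Z^{k}$ is \emph{invariant} if $\Phi(\gamma x,\gamma z)=\Phi(x,z)$.
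\end{notation}

Harmonic forms with values in flat Hilbert bundles were used by Mok \cite{M95} and by Korevaar and Schoen \cite{KS}. Elliptic regularity and the K\"ahler identities are local and hold for these forms as in the scalar case. In particular the $(1,0)$-part of a harmonic $1$-form on $X$ is harmonic, hence closed and holomorphic. In our situation the harmonic form has in addition a bounded primitive.

\begin{lemma}\label{Phi}
Let $\sigma\in\mathcal{S}_{k}$. There is an invariant Borel function $\Phi^{\sigma}:\Xt\times Z^{k}\rightarrow[0,1]$, pluriharmonic in the first variable, such that:

i) the forms $\alpha^{\sigma}_{z}=\partial\Phi^{\sigma}(\cdot,z)$ define a closed holomorphic $\mathcal{H}_{k}$-valued $1$-form $\alpha^{\sigma}$ on $X$;

ii) if $G\subset\Gamma$ is a subgroup, $W\subset Z^{k}$ is a $G$-invariant Borel set, $x_{0}\in\Xt$, and $\Phi^{\sigma}(\gamma x_{0},\cdot)=\Phi^{\sigma}(x_{0},\cdot)$ a.e. on $W$ for all $\gamma\in G$, then $\sigma$ is $G$-trivial on $W$.
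\end{lemma}

\begin{proof}
Let $\mathcal{E}$ be the affine space of the invariant real measurable functions $\Phi$ such that $x\mapsto\Phi(x,\cdot)-\sigma$ belongs to the Sobolev space $W^{1,2}_{loc}(\Xt,\mathcal{H}_{k})$. If $\chi\in C_{c}^{\infty}(\Xt)$ is real and $\sum_{\gamma}\chi\circ\gamma=1$, then $\sum_{\gamma}\chi(\gamma x)\sigma(\gamma z)$ belongs to $\mathcal{E}$ by Lemma \ref{L2}. Let $\Phi_{j}$ be a minimizing sequence for the energy $\int_{X}\Vert d\Phi\Vert^{2}\omega^{n}$ on $\mathcal{E}$, where $d$ acts on the first variable. Since $0\leqslant\sigma\leqslant1$, truncation at the levels $0$ and $1$ preserves $\mathcal{E}$ and does not increase the energy. So we may suppose that $0\leqslant\Phi_{j}\leqslant1$.

By the parallelogram law, $d\Phi_{j}$ converges in $L^{2}$ to a real $\mathcal{H}_{k}$-valued $1$-form $\eta$ on $X$. This form is closed and orthogonal to the differentials of the smooth $\mathcal{H}_{k}$-valued $0$-forms, so it is harmonic. After passing to a subsequence, $\Phi_{j}$ converges weak-$\ast$ in $L^{\infty}(\Xt\times Z^{k})$ to an invariant function $\Phi$ with values in $[0,1]$, and $d\Phi=\eta$ in the sense of distributions. As $\eta^{1,0}$ is closed and holomorphic, $\Phi(\cdot,z)$ is a pluriharmonic distribution for almost every $z$. Modifying $\Phi$ on a null set, we obtain a function $\Phi^{\sigma}=\Phi$ satisfying i).

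The map $x\mapsto\Phi(x,\cdot)-\Phi(x_{0},\cdot)$ is a primitive of $\eta$ with values in $\mathcal{H}_{k}$. By the Poincar\'e inequality there are $v_{j}\in L^{2}(Z^{k})$ such that
\begin{equation*}
\Phi_{j}(x,\cdot)-\Phi(x,\cdot)+\Phi(x_{0},\cdot)-(\sigma-v_{j})\rightarrow0\qquad\text{in }L^{2}_{loc}(\Xt,\mathcal{H}_{k}).
\end{equation*}
Since $\Phi_{j}-\Phi$ is invariant, it follows that
\begin{equation*}
(\sigma-v_{j})\circ\gamma-(\sigma-v_{j})\rightarrow\Phi(\gamma^{-1}x_{0},\cdot)-\Phi(x_{0},\cdot)\qquad\text{in }L^{2}(Z^{k})
\end{equation*}
for every $\gamma\in\Gamma$. This gives ii).
\end{proof}

By the mean value property, $x\mapsto\Phi^{\sigma}(x,\cdot)$ is a smooth map from $\Xt$ to $L^{\infty}(Z^{k})$. We can therefore apply to it the following version of Gromov's cup product lemma (\cite{Gr}, \cite{ABR}).

\begin{lemma}\label{cup}
Let $\alpha$ be a closed holomorphic $\mathcal{H}_{k}$-valued $1$-form on $X$. Let $\Psi$ be an invariant real measurable function on $\Xt\times Z^{k}$ such that $x\mapsto\Psi(x,\cdot)-\Psi(x_{0},\cdot)$ is a smooth pluriharmonic map to $L^{\infty}(Z^{k})$. Then $\partial\Psi\wedge\alpha=0$.
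\end{lemma}

\begin{proof}
The form $\Theta=\partial\Psi\wedge\alpha$ is a closed $\mathcal{H}_{k}$-valued $(2,0)$-form on $X$, and $(\arctan\Psi)\alpha$ is a smooth $\mathcal{H}_{k}$-valued $1$-form on $X$. By Stokes' formula and by comparing types,
\begin{equation*}
0=\int_{X}d\left(\int_{Z^{k}}(\arctan\Psi)\,\alpha\wedge\overline{\Theta}\,dm\right)\wedge\omega^{n-2}=\int_{X}\left(\int_{Z^{k}}\frac{\Theta\wedge\overline{\Theta}}{1+\Psi^{2}}\,dm\right)\wedge\omega^{n-2}.
\end{equation*}
Since $\Theta\wedge\overline{\Theta}\wedge\omega^{n-2}$ is a positive multiple of $|\Theta|^{2}\omega^{n}$, we get $\Theta=0$.
\end{proof}

\begin{definition}
A \emph{form of rank one} is a nonzero closed holomorphic $\mathcal{H}_{2}$-valued $1$-form $\alpha$ on $X$ such that the linear map $\alpha(x):T^{1,0}_{x}\Xt\rightarrow\mathcal{H}_{2}$ has rank at most $1$ for every $x$.
\end{definition}

\begin{proposition}\label{exists rank one}
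If the action of $\Gamma$ on $\Io$ is not of affine type, there is a form of rank one.
\end{proposition}

\begin{proof}
Let $W\subset Z^{2}$ be given by Proposition \ref{nonvanishing}. The set of the $z\in W\times Z^{k-2}$ such that $\alpha^{\sigma}_{z}\equiv0$ for all $\sigma\in\mathcal{S}_{k}$ is invariant. By Lemma \ref{Phi} ii), every $\sigma\in\mathcal{S}_{k}$ is $\Gamma$-trivial on it. So this set is null.

Taking $k=2$, we find $\sigma\in\mathcal{S}_{2}$ such that $\alpha=\mathbf{1}_{W}\alpha^{\sigma}$ is not zero. Taking $k=4$, we find that for almost every $(z,z')\in W\times W$ there is $\sigma'\in\mathcal{S}_{4}$ with $\alpha^{\sigma'}_{(z,z')}\not\equiv0$. We apply Lemma \ref{cup} to each of the forms $\alpha^{\sigma'}$ and to the two functions $\Phi^{\sigma}(x,z)$ and $\Phi^{\sigma}(x,z')$ on $\Xt\times Z^{4}$. For almost every $(z,z')$ and every $\sigma'$ we obtain
\begin{equation*}
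\alpha^{\sigma}_{z}\wedge\alpha^{\sigma'}_{(z,z')}\equiv0,\qquad\alpha^{\sigma}_{z'}\wedge\alpha^{\sigma'}_{(z,z')}\equiv0.
\end{equation*}
These are holomorphic forms on the connected manifold $\Xt$. So $\alpha^{\sigma}_{z}\wedge\alpha^{\sigma}_{z'}\equiv0$ for almost every $(z,z')\in W\times W$, which means that $\alpha$ has rank one.
\end{proof}

\section{The pencil associated to a form of rank one}\label{rankone}

The following factorization is of a classical kind (see \cite{St} and \cite{M92}). We give a proof because the target has infinite dimension.

\begin{lemma}\label{factor}
Let $F:\Xt\rightarrow\mathcal{H}$ be a nonconstant holomorphic map of rank at most $1$ to a Hilbert space, equivariant for an affine isometric action of $\Gamma$. There are a connected Riemann surface $\Sigma$ with a holomorphic action of $\Gamma$, an equivariant holomorphic surjection $q:\Xt\rightarrow\Sigma$, and a holomorphic map $f:\Sigma\rightarrow\mathcal{H}$ such that $F=f\circ q$. If $F\circ\gamma=F$, then $\gamma$ acts trivially on $\Sigma$.
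\end{lemma}

\begin{proof}
Let $\mathcal{A}$ be the unital algebra generated by the functions $\ell\circ F$, $\ell\in\mathcal{H}^{\ast}$, and let $K$ be its field of fractions. Both are $\Gamma$-invariant.

Fix $x\in\Xt$ and a nonconstant $h\in\mathcal{A}$ with $h(x)=0$. Choose coordinates $(w,y)\in\C\times\C^{n-1}$ centered at $x$ such that $h(w,0)\not\equiv0$. The point $x$ has arbitrarily small connected neighborhoods $U$ such that $(h,y)$ is a finite branched covering from $U$ onto a polydisc and $dh\neq0$ on $U\setminus\{h=0\}$. Set $D=U\cap\{y=0\}$. For $c\neq0$, every component of $U\cap\{h=c\}$ is mapped by $y$ onto a polydisc centered at $0$, so it meets $D$. The map $F$ is constant on this component because $dF\wedge dh=0$. Hence
\begin{equation}
F(U\setminus\{h=0\})\subset F(D\setminus\{x\}). \label{disc}
\end{equation}

In particular a nonzero element of $\mathcal{A}$ does not vanish identically on $D$ near $x$. So the restriction to $D$ of every nonzero element of $K$ has an order at $x$. These orders form a group $e\Z$ with $e>0$. Let $g=a/b$, with $a,b\in\mathcal{A}$, have order $e$, and change the coordinate on $D$ so that $g=w^{e}$ near $x$. The Taylor series of an element of $\mathcal{A}$ on $D$ contains only powers of $w^{e}$. Otherwise, subtracting a polynomial in $g$, we would get an order which is not in $e\Z$. Thus $F=f_{x}\circ g$ on $D$ near $x$, with $f_{x}$ holomorphic. For $U$ small, $b$ has no zero on $D\setminus\{x\}$. Then (\ref{disc}) shows that $g$ is bounded on $U\setminus\{h=0\}$, hence holomorphic on $U$, and that $F=f_{x}\circ g$ on $U$. Consequently every $k\in K$ is equal on $U$ to $k_{x}\circ g$, where $k_{x}$ is meromorphic on the domain $\Delta_{x}=g(U)$.

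So the elements of $K$ are holomorphic maps from $\Xt$ to $\mathbb{P}^{1}$. Let $q:\Xt\rightarrow(\mathbb{P}^{1})^{K}$ be the evaluation map and let $\Sigma$ be its image. On $U$ we have $q=j_{x}\circ g$, where $j_{x}=(k_{x})_{k\in K}:\Delta_{x}\rightarrow\Sigma$ is injective because $g\in K$.

We check that the maps $j_{x}$ form an atlas. Suppose that $j_{x}(\zeta)=j_{x'}(\zeta')$. Let $\widetilde{g}\in K$ be the function chosen at $x'$ and set $\phi=\widetilde{g}_{x}$, so that $\phi(\zeta)=\zeta'$. Let $k\in K$ be finite at this point of $\Sigma$, and let $P_{N}$ be the Taylor polynomial of $k_{x'}$ at $\zeta'$ of degree less than $N$. The element $(k-P_{N}(\widetilde{g}))/(\widetilde{g}-\zeta')^{N}$ of $K$ is finite at $j_{x'}(\zeta')$, hence at $j_{x}(\zeta)$. So $k_{x}-k_{x'}\circ\phi$ vanishes to infinite order at $\zeta$. Applying this to $k$ or to $1/k$, we get $j_{x}=j_{x'}\circ\phi$ on every connected neighborhood of $\zeta$ in $\phi^{-1}(\Delta_{x'})$.

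For this atlas $q$ and the elements of $K$ are holomorphic. These elements separate the points of $\Sigma$, so $\Sigma$ is Hausdorff. The maps $f_{x}$ define $f$. The action of $\Gamma$ on $K$ induces an action on $\Sigma$, which is holomorphic because $q$ is open and the charts belong to $K$. If $F\circ\gamma=F$, then $\gamma$ acts trivially on $K$, hence on $\Sigma$.
\end{proof}

The action of $\Gamma$ on $\Sigma$ could a priori be nondiscrete. The following property of $\mathcal{H}_{2}$ will be used to exclude this.

\begin{lemma}\label{eigen}
Let $v\in\mathcal{H}_{2}$, $v\neq0$. If $\pi(\gamma)v=\lambda v$, then $\lambda=1$. The stabilizer of $v$ in $\Gamma$ has a fixed point in $\Io$.
\end{lemma}

\begin{proof}
The images $\mu_{1},\mu_{2}$ of the measure $|v|^{2}m$ under $t_{1},t_{2}$ are nonzero, finite and absolutely continuous. If $\pi(\gamma)v=\lambda v$, they are $\gamma$-invariant. So they are carried by the nonisolated fixed points of $\gamma$, where $\gamma'=1$. Hence $\gamma z=z$ for almost every $z$ such that $v(z)\neq0$, and $\lambda=1$. Moreover $\gamma$ fixes each point of the support of $\mu_{1}$, and this support meets $\Io$.
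\end{proof}

\begin{proposition}\label{pencil}
If there is a form of rank one, there is a pencil $p$ such that $R_{p}$ has a fixed point in $\Io$.
\end{proposition}

\begin{proof}
Let $F:\Xt\rightarrow\mathcal{H}_{2}$ be a primitive of the form. Then $F\circ\gamma=\pi(\gamma)F+c(\gamma)$ with $c(\gamma)\in\mathcal{H}_{2}$. Let $\Sigma,q,f$ be given by Lemma \ref{factor}. Since $f$ is not constant, the universal covering $\widetilde{\Sigma}$ is $\C$ or the unit disc. Let $\widetilde{q}:\Xt\rightarrow\widetilde{\Sigma}$ and $\widetilde{f}:\widetilde{\Sigma}\rightarrow\mathcal{H}_{2}$ be lifts of $q$ and $f$. Let $\Lambda$ be the group of all lifts to $\widetilde{\Sigma}$ of the automorphisms of $\Sigma$ induced by $\Gamma$. The map $\widetilde{q}$ is equivariant for a homomorphism $r:\Gamma\rightarrow\Lambda$. The group $\Lambda$ acts cocompactly because $q$ is surjective. If $\delta\in\Lambda$ lifts $\gamma$, then
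\begin{equation}
\widetilde{f}\circ\delta=\pi(\gamma)\widetilde{f}+c(\gamma). \label{equiv}
\end{equation}

We claim that $\Lambda$ acts freely. If $\delta$ has a fixed point, we may suppose that $\delta(\zeta)=\lambda\zeta$. Write $\widetilde{f}=\sum v_{j}\zeta^{j}$. By (\ref{equiv}), $\pi(\gamma)v_{j}=\lambda^{j}v_{j}$ for $j\geqslant1$, and Lemma \ref{eigen} gives $\lambda^{j}v_{j}=v_{j}$. So $\widetilde{f}\circ\delta=\widetilde{f}$ and $F\circ\gamma=F$. Therefore $\gamma$ acts trivially on $\Sigma$, and $\delta$ is a deck transformation with a fixed point. Hence $\delta=id$.

If $\widetilde{\Sigma}=\C$, then $\Lambda$ consists of translations. By (\ref{equiv}) the function $\Vert\widetilde{f}'\Vert$ is $\Lambda$-invariant, hence bounded. By Liouville's theorem $\widetilde{f}'$ is a constant nonzero vector, and it is fixed by $\Gamma$. This contradicts Lemma \ref{eigen}, since $\Gamma$ has no fixed point in $\Io$.

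So $\widetilde{\Sigma}$ is the upper half plane and $\Lambda$ is a subgroup of $PSL_{2}(\R)$ without elliptic elements. Such a group is discrete or elementary \cite[Theorem 8.4.1]{Bea}, and in the second case it fixes a boundary point. Suppose that $\Lambda$ fixes $\infty$. Then the form $d(\operatorname{Re}\zeta)/\operatorname{Im}\zeta$ is a $\Lambda$-invariant primitive of the hyperbolic area form. The pull-back of the area form by $\widetilde{q}$ is thus an exact, semipositive and nonzero $(1,1)$-form on $X$. Integrating it against $\omega^{n-1}$ gives a contradiction.

Hence $\Lambda$ is discrete, and $\widetilde{q}$ induces a nonconstant holomorphic map $X\rightarrow\widetilde{\Sigma}/\Lambda$. Let $p$ be the pencil given by its Stein factorization. The map $\widetilde{q}$ is constant on each $\widetilde{Y}$, so $r(R_{p})$ has a fixed point in $\widetilde{\Sigma}$ and is therefore trivial. By (\ref{equiv}), $R_{p}$ fixes all the vectors $\widetilde{f}'(\zeta)$. We conclude by Lemma \ref{eigen}.
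\end{proof}

\section{The action of the fibre group}\label{fibre}

\begin{proposition}\label{trivial}
Let $p$ be a pencil. If $R_{p}$ has a fixed point in $\Io$, then $R_{p}$ acts trivially on $I$.
\end{proposition}

\begin{proof}
Set $R=R_{p}$ and suppose that $I\setminus\Fix(R)$ has a component $J$. By Proposition \ref{normal}, the orbit of $J$ is infinite and the action of $R$ on $J$ is not of affine type. By Proposition \ref{nonvanishing}, there are an $R$-invariant Borel set $W\subset Z(J)^{2}$ and $\sigma\in\mathcal{S}_{2}$ which is not $R$-trivial on $W$.

For an open interval $B\subset\Io$, set
\begin{equation*}
\beta_{B}=i\int_{Z(B)^{2}}\alpha^{\sigma}_{z}\wedge\overline{\alpha^{\sigma}_{z}}\,dm(z).
\end{equation*}
This is a smooth closed semipositive $(1,1)$-form on $\Xt$, and $\gamma^{\ast}\beta_{\gamma B}=\beta_{B}$. The forms $\beta_{\gamma J}$ are $R$-invariant, so they descend to $\Xt/R$. Let $\widehat{Y}=\widetilde{Y}/R$ be as in Remark \ref{rem pencil} ii). Since $\widehat{Y}$ and $\gamma^{-1}\widehat{Y}$ are homologous,
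\begin{equation*}
\int_{\widehat{Y}}\beta_{\gamma J}\wedge\omega^{n-2}=\int_{\gamma^{-1}\widehat{Y}}\beta_{J}\wedge\omega^{n-2}=\int_{\widehat{Y}}\beta_{J}\wedge\omega^{n-2}.
\end{equation*}
The intervals in the orbit of $J$ are pairwise disjoint, so the sum of these integrals over the orbit is at most $\int_{\widehat{Y}}\beta_{\Io}\wedge\omega^{n-2}<\infty$. As the orbit is infinite, $\int_{\widehat{Y}}\beta_{J}\wedge\omega^{n-2}=0$.

It follows that the restriction of $\alpha^{\sigma}_{z}$ to $\widetilde{Y}$ vanishes for almost every $z\in Z(J)^{2}$. For these $z$, the real function $\Phi^{\sigma}(\cdot,z)$ is constant on the connected $R$-invariant manifold $\widetilde{Y}$. By Lemma \ref{Phi} ii), applied with $x_{0}\in\widetilde{Y}$, the function $\sigma$ is $R$-trivial on $W$. This is a contradiction.
\end{proof}

\section{Factorization of actions and rigidity}\label{final}

\begin{theorem}\label{main}
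Let $X$ be a compact connected K\"ahler manifold and let $\rho:\pi_{1}(X)\rightarrow\Diff^{2}_{+}([0,1])$ be a homomorphism without fixed point in $]0,1[$. If the image of $\rho$ is not abelian, there are a pencil $p:X\rightarrow C$, with $C$ of genus at least $2$, and a homomorphism $\rho_{C}:\pi_{1}(C)\rightarrow\Diff^{2}_{+}([0,1])$ such that $\rho=\rho_{C}\circ p_{\ast}$.
\end{theorem}

\begin{proof}
If $X$ is a curve we take $p=id$, so we suppose that $n\geqslant2$. It is enough to find a pencil $p$ such that $R_{p}$ has a fixed point in $\Io$. Indeed, $\rho$ then kills $R_{p}$ by Proposition \ref{trivial}. Since $\Diff^{2}_{+}(I)$ is torsion free, $\rho$ factors through $\pi_{1}(C)$ by Remark \ref{rem pencil} i). This group is not abelian, so $C$ has genus at least $2$.

If the action on $\Io$ is not of affine type, the pencil is given by Propositions \ref{exists rank one} and \ref{pencil}. So suppose that (\ref{theta}) holds. If the image of $(a,b)$ is not abelian, the pencil is given by Lemma \ref{affine rep} and Remark \ref{rem affine}.

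Suppose now that the image of $(a,b)$ is abelian. If $a\not\equiv1$, this image fixes a point $c\in\R$. Each of the invariant intervals $\{\theta>c\}$ and $\{\theta<c\}$ is empty or equal to $\Io$, and one of them is not empty. Replacing $\theta$ by $\log(\theta-c)$ or by $-\log(c-\theta)$, we may thus suppose in all cases that
\begin{equation*}
\theta\circ\gamma=\theta+\tau(\gamma)
\end{equation*}
for a homomorphism $\tau:\Gamma\rightarrow\R$. The group $R=\ker\tau$ has a fixed point in $\Io$, so $\tau\neq0$. It acts nontrivially because $\rho(\Gamma)$ is not abelian. Hence $\theta$ is not injective, and $\tau(\Gamma)$ is infinite cyclic by Lemma \ref{dense}. If $R$ is not finitely generated, Theorem \ref{NR} gives a pencil with $R_{p}\subset R$, as required.

It remains to consider the case where $R$ is finitely generated. By Propositions \ref{normal} and \ref{nonvanishing}, there are an $R$-invariant Borel set $W\subset Z^{2}$ and $\sigma\in\mathcal{S}_{2}$ which is not $R$-trivial on $W$. By Lemma \ref{Phi} ii), $\alpha^{\sigma}\neq0$. Let $u$ satisfy (\ref{u}). The function $\Psi(x,z)=u(x)-\theta(t_{1})$ is invariant and satisfies the hypothesis of Lemma \ref{cup}. So $\partial u\wedge\alpha^{\sigma}=0$. Since $\partial u\not\equiv0$, the form $\alpha^{\sigma}$ has rank one, and Proposition \ref{pencil} gives the pencil.
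\end{proof}

\begin{theorem}\label{kernel}
Let $X$ be a compact connected K\"ahler manifold and $\Gamma=\pi_{1}(X)$. Let $p_{i}:X\rightarrow C_{i}$, $1\leqslant i\leqslant\nu$, be its pencils with base of genus at least $2$. The following subgroups of $\Gamma$ are equal:

i) the intersection $N_{1}$ of the kernels of all homomorphisms to free groups;

ii) the kernel $N_{2}$ of $\Gamma\rightarrow(H_{1}(X,\Z)/\mathrm{torsion})\times\prod_{i}\pi_{1}(C_{i})$;

iii) the intersection $N_{3}$ of the kernels of all homomorphisms to $\Diff^{2}_{+}([0,1])$.

This subgroup is the kernel of a homomorphism to $\Diff^{\infty}_{+}([0,1])$. In particular, for $2\leqslant r\leqslant\infty$, the group $\Gamma$ embeds in $\Diff^{r}_{+}([0,1])$ if and only if it is residually free, and if and only if it embeds in a product of finitely many closed orientable surface groups and a free abelian group.
\end{theorem}

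\begin{proof}
Closed orientable surface groups are residually free \cite{Ba}, so $N_{1}\subset N_{2}$. Given a $C^{2}$ action, we apply Theorem \ref{main} to the closure of each component of $I\setminus\Fix(\Gamma)$. This shows that $N_{2}\subset N_{3}$.

It remains to find a $C^{\infty}$ action with kernel $N_{1}$, which is a standard construction. Enumerate the elements $\gamma_{1},\gamma_{2},\dots$ of $\Gamma\setminus N_{1}$ and choose disjoint nondegenerate compact intervals $I_{j}\subset\Io$. Choose a homomorphism to a finitely generated free group which maps $\gamma_{j}$ to a nontrivial word $w_{j}$. The group $PSL_{2}(\R)$ is connected and contains nonabelian free groups. By analyticity, $w_{j}$ is nontrivial on tuples of M\"obius maps arbitrarily close to the identity. We multiply the displacements of these maps by a cutoff function supported in $I_{j}$ and equal to $1$ near its midpoint. This gives an action of $\Gamma$ supported in $I_{j}$ in which $\gamma_{j}$ acts nontrivially, and in which the elements of a fixed finite generating set are within $2^{-j}$ of the identity in the $C^{j}$ norm. The union of these actions is of class $C^{\infty}$ and has kernel $N_{1}$.
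\end{proof}

\begin{corollary}
If $X$ has no pencil with base of genus at least $2$, every homomorphism $\pi_{1}(X)\rightarrow\Diff^{2}_{+}([0,1])$ has abelian image.
\end{corollary}

\begin{corollary}\label{hyperbolic}
A nontrivial Gromov hyperbolic K\"ahler group which embeds in $\Diff^{2}_{+}([0,1])$ is the fundamental group of a closed surface.
\end{corollary}

\begin{proof}
The group is torsion free and contains no $\Z^{2}$. It is not abelian, because $\Z$ is not a K\"ahler group. Two nontrivial normal subgroups cannot have trivial intersection, since they would then commute. As $N_{2}$ is trivial, one of the surjections $(p_{i})_{\ast}$ is injective.
\end{proof}

\begin{corollary}
No lattice of $PU(n,1)$, $n\geqslant2$, acts faithfully on $[0,1]$ by $C^{2}$ diffeomorphisms, orientation preserving or not.
\end{corollary}

\begin{proof}
Passing to a subgroup of index at most $2$, we may suppose that the lattice embeds in $\Diff^{2}_{+}(I)$, so it is torsion free. If it is cocompact, it is a hyperbolic K\"ahler group of cohomological dimension $2n>2$, which contradicts Corollary \ref{hyperbolic}. Otherwise it contains a nonabelian nilpotent group, which is excluded by \cite{PT}.
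\end{proof}

In particular the lattice of \cite{AS} is a locally indicable hyperbolic group which has no subgroup of finite index embedding in $\Diff^{2}_{+}([0,1])$.

\begin{example}\label{sharp}
Theorem \ref{main} is false in class $C^{1+\varepsilon}$ for every $0<\varepsilon<1$. Let $H$ be the integral Heisenberg group. By Castro, Jorquera and Navas \cite{CJN}, it embeds in $\Diff^{1+\varepsilon}_{+}(I)$. We restrict the action to the closure of a component of $I\setminus\Fix(H)$ on which the center acts nontrivially. The resulting action has no interior fixed point, and it is faithful because every nontrivial normal subgroup of $H$ meets the center.

Let $X=C\times E$, where $C$ has genus $2$ and $E$ is an elliptic curve. Mapping $\pi_{1}(C)$ onto $H$ and $\pi_{1}(E)$ onto the center of $H$, we obtain a nonabelian $C^{1+\varepsilon}$ action of $\pi_{1}(X)$ without interior fixed point, in which $\pi_{1}(E)$ acts nontrivially. Every pencil of $X$ with base of genus at least $2$ contracts the curves $\{c\}\times E$, so the action factors through none of them.
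\end{example}

\end{document}
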